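\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newcommand{\p}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\mcX}{\mathcal{X}}
\newcommand{\mcY}{\mathcal{Y}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\Fal}{\mathrm{Fal}}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\length}{length}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{opm}[thm]{Remark}

\begin{document}

\title{Quadratic bounds for Arakelov invariants of Belyi curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

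\begin{abstract}
We show that a curve over $\Qbar$ of genus $g\geq 1$ and Belyi degree $d$ has Faltings height at most $gd$. Its discriminant, its delta invariant and the self-intersection of its dualizing sheaf are at most $12gd$. Javanpeykar's bounds for these invariants are of order $gd^5$ or $g^2d^5$. Our bounds for the height, the discriminant and the self-intersection are attained up to a constant factor by explicit hyperelliptic curves over $\Q$. Consequently, the maximum of each of these three invariants on the curves of Belyi degree at most $d$ has order of magnitude $d^2$. We also obtain bounds of order $g\log g$ for all congruence modular curves and all Galois Belyi curves, and a bound for arbitrary covers of the projective line which is linear in the logarithmic height of the branch points.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

We determine, up to a constant factor, the largest Faltings height of a curve whose Belyi degree does not exceed a given bound. The method also applies to other Arakelov invariants and to covers with more than three branch points.

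\subsection{Bounds for Arakelov invariants in the Belyi degree}

Let $X$ be a curve over $\Qbar$ of genus $g\geq 1$. A \emph{Belyi map} on $X$ is a finite morphism $X\to\p^1_{\Qbar}$ with no branch points other than $0$, $1$ and $\infty$. Such maps exist by \cite{Belyi}, and the least degree of one is the \emph{Belyi degree} $\deg_B(X)$. The Riemann--Hurwitz formula gives $\deg_B(X)\geq 2g+1$.

We study four stable invariants of $X$, recalled in Section \ref{invariants}: the Faltings height $h_{\Fal}(X)$, the self-intersection $e(X)$ of the dualizing sheaf, the discriminant $\Delta(X)$ and the delta invariant $\delta_{\Fal}(X)$. Javanpeykar \cite[Theorem 1.1.1]{Jav} bounded all four by polynomials in $d=\deg_B(X)$. His upper bounds are, in this order,
\[ 13\cdot 10^6 gd^5,\qquad 3\cdot 10^7(g-1)d^5,\qquad 5\cdot 10^8g^2d^5,\qquad 2\cdot 10^8gd^5. \]
Wilms \cite{Wilms1} later bounded $\delta_{\Fal}(X)$ from below linearly in $g$. Through the Noether formula this removes a factor $g$ from the bound for $\Delta(X)$. We know of no earlier improvement of the exponent $5$ for general curves. Our first theorem lowers it to $1$.

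\begin{thm}\label{mainthm}
Every curve $X$ over $\Qbar$ of genus $g\geq 1$ satisfies
\[ \begin{array}{ccccc}
-g\log(\sqrt2\,\pi) & \leq & h_{\Fal}(X) & \leq & g\deg_B(X)\\
0 & \leq & e(X) & \leq & 12\,g\deg_B(X)\\
0 & \leq & \Delta(X) & \leq & 12\,g\deg_B(X)\\
-2g\log(2\pi^4) & \leq & \delta_{\Fal}(X) & \leq & 12\,g\deg_B(X).
\end{array} \]
\end{thm}

Only the upper bounds are new. The lower bounds for $h_{\Fal}$, $e$ and $\delta_{\Fal}$ are due to Bost, Faltings and Wilms, respectively. It is convenient to work with the non-negative normalization
\[ h^+(X):=h_{\Fal}(X)+g\log(\sqrt2\,\pi). \]
Our second theorem provides curves with large invariants.

\begin{thm}\label{lowerthm}
There is an absolute constant $c>0$ with the following property. For all integers $g\geq 2$ and $d\geq 8g$, there is a hyperelliptic curve $X$ of genus $g$, defined over $\Q$, with $\deg_B(X)\leq d$ and
\[ \min\bigl(h^+(X),\,e(X),\,\Delta(X)\bigr)\geq c\,g^2\log(d/g). \]
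\end{thm}

We use $g<\deg_B(X)/2$ in the first theorem and take $g=\lfloor d/8\rfloor$ in the second. This gives the exact rate of growth in the Belyi degree.

\begin{cor}\label{quadratic}
Let $I$ be one of the invariants $h_{\Fal}$, $e$ and $\Delta$. There is an absolute constant $c'>0$ such that, for all sufficiently large $d$,
\[ c'd^2\leq \max_{\deg_B(X)\leq d} I(X)\leq 6d^2, \]
where $X$ runs through the curves over $\Qbar$ of positive genus.
\end{cor}

\begin{opm}
By Theorem \ref{lowerthm}, the factor $\deg_B(X)$ in the first three upper bounds of Theorem \ref{mainthm} cannot be replaced by any function which is $o(\deg_B(X))$. Two finer questions are not settled here. First, our upper and lower bounds match when $g$ and $d$ are comparable, but not when $g=o(d)$. For fixed genus they place the largest Faltings height between constant multiples of $\log d$ and $d$. Secondly, we do not know whether the upper bound for $\delta_{\Fal}$ has the right order of magnitude.
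\end{opm}

\subsection{Outline of proof}

The proof in \cite{Jav} goes through the Arakelov height of a non-Weierstrass point, and the exponent $5$ comes from an estimate for Arakelov--Green functions. We make no use of these functions. By the Noether formula and Wilms's inequality, it is enough to bound the Faltings height (Lemma \ref{reduction}). We do so by evaluating regular differentials at the points of a single fibre of a Belyi map. This is an elementary case of Bost's slope method \cite{Bost}. Clifford's theorem shows that only the average height of the evaluation maps matters (Proposition \ref{average}).

We take the fibre over a primitive sixth root of unity. At the infinite places the evaluation maps are bounded independently of the cover, by the mean value inequality (Section \ref{infinite}). At a finite place, the product of the values of a differential along the fibre is a value of a polynomial, so it is bounded by a Gauss norm. We estimate this norm with two ingredients taken from \cite[Sections 4.1 and 4.2]{Jav}: the normalization of $\p^1_{O_K}$ in the function field of the curve, and Lenstra's bound for the different. The estimate is akin to the bound of Dwork and Robba \cite{DwRo} for the $p$-adic radius of convergence of an algebraic function. Theorem \ref{mainthm} follows in Section \ref{proofmain}.

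Theorem \ref{lowerthm} is proved in Section \ref{large}. The Pad\'e approximants to $x^a$ at $x=1$ give rise to a Belyi map on the line. Their numerator and denominator have many common roots modulo many primes. On a double cover branched at the roots of both, each common root produces a node of the stable reduction.

\subsection{Arakelov invariants of covers with arbitrary branch locus}

Let $h(b)$ denote the absolute logarithmic Weil height of $b\in\p^1(\Qbar)$, so that $h(\infty)=0$.

\begin{thm}\label{coverthm}
Let $X$ be a curve over $\Qbar$ of genus $g\geq1$, and let $X\to\p^1_{\Qbar}$ be a finite morphism of degree $d$ whose branch points lie in the finite set $B$. Then
\[ h^+(X)\leq g\Bigl(d+\sum_{b\in B}(1+h(b))\Bigr), \]
and $e(X)$, $\Delta(X)$ and $\delta_{\Fal}(X)$ are at most twelve times the right-hand side.
\end{thm}

The corresponding bound in \cite[Theorem 1.3.1]{Jav} is $13\cdot10^6g(4NH_B)^{45N^32^{N-2}N!}d^5$, where $N$ is the size of the Galois orbit of $B$ and $\log H_B=\max_{b\in B}h(b)$. Bilu and Strambi \cite{BiSt} bound the height of a plane model of the cover linearly in $\log H_B$, but their bound is not polynomial in $d$. The curves $y^2=x(x-1)(x-b)$ show that linear growth in $h(b)$ cannot be avoided.

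\subsection{Modular curves and Galois Belyi curves}

Our estimates improve when the monodromy group is small; see Theorem \ref{refined}. As in \cite{Jav}, a \emph{modular curve} is the compactified quotient of the upper half-plane by a congruence subgroup of $\mathrm{SL}_2(\Z)$. A \emph{Galois Belyi curve} is a curve $X$ of genus at least two for which $X\to X/\mathrm{Aut}(X)$ can be identified with a Belyi map. Fermat curves of degree at least four and Hurwitz curves are of this kind.

\begin{cor}\label{modular}
If $X$ is a modular curve of genus $g\geq 1$ or a Galois Belyi curve of genus $g$, then
\[ \max\bigl(12h_{\Fal}(X),\,e(X),\,\Delta(X),\,|\delta_{\Fal}(X)|\bigr)\leq 36\,g\log(128(g+1)). \]
\end{cor}

\begin{opm}
The bound in \cite[Corollary 1.5.1]{Jav} is of order $g^7$. The order $g\log g$ is optimal for the Faltings height in both classes of curves, as the known asymptotics for special families show. Jorgenson and Kramer \cite{JoKr} proved that $h_{\Fal}(X_0(N))\sim\frac g3\log N$ for squarefree $N$ prime to $6$, and lower order terms are found in \cite{JKSS}. Wilms \cite{Wilms2} proved that the height of $y^2=x^n-1$, for odd $n$, is asymptotic to $\frac n8\log n$.
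\end{opm}

\subsection*{Conventions}
Curves over fields are smooth, projective and geometrically connected. For a place $v$ of a number field $K$, the absolute value $|\cdot|_v$ extends the usual real or $p$-adic one on $\Q$, and $c_v=[K_v:\Q_v]/[K:\Q]$. The weights $c_v$ of the places over a given place of $\Q$ add up to $1$. We write $\log^+x=\log\max(1,x)$. The von Mangoldt function is $\Lambda$, and $\psi(x)=\sum_{m\leq x}\Lambda(m)$. We shall use that $\psi(x)\leq 1.04x$ for all $x>0$; see \cite[Theorem 12]{RoSc}.

\section{Arakelov geometry of curves}

In this section we reduce the upper bounds to an estimate for the values of regular differentials at sufficiently many points.

\subsection{The stable invariants}\label{invariants}

Let $X$ be a curve over $\Qbar$ of genus $g\geq1$. Choose a number field $K$ over which $X$ has a model whose minimal regular model $\mcX\to\Spec O_K$ is semi-stable. Put
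\[ M=\rH^0(\mcX,\omega_{\mcX/O_K}),\qquad V=M\otimes_{O_K}K=\rH^0(\mcX_K,\Omega^1). \]
By semi-stability, replacing $K$ by a finite extension $L$ replaces $M$ by $M\otimes_{O_K}O_L$. For each embedding $\sigma:K\to\C$, the space $V\otimes_\sigma\C$ has the hermitian norm given by $\|\omega\|^2=\frac i2\int_{\mcX_\sigma}\omega\wedge\overline\omega$. With the normalizations of \cite[Section 2.3]{Jav},
\begin{align*}
h_{\Fal}(X)&=\frac{\widehat{\deg}\det M}{[K:\Q]}, & e(X)&=\frac{(\omega_{\mcX/O_K},\omega_{\mcX/O_K})}{[K:\Q]},\\
\Delta(X)&=\frac{\sum_{\mathfrak p}\delta_{\mathfrak p}\log\#k(\mathfrak p)}{[K:\Q]}, & \delta_{\Fal}(X)&=\frac{\sum_\sigma\delta_{\Fal}(\mcX_\sigma)}{[K:\Q]}.
\end{align*}
Here $(\cdot,\cdot)$ is Arakelov's intersection pairing, $\delta_{\mathfrak p}$ is the number of nodes of the geometric fibre over $\mathfrak p$, and $\delta_{\Fal}(\mcX_\sigma)$ is defined in \cite{Faltings}. None of these numbers depends on $K$.

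\begin{lem}\label{reduction}
The lower bounds of Theorem \ref{mainthm} hold, and
\[ \max\bigl(e(X),\Delta(X),\delta_{\Fal}(X)\bigr)\leq 12h^+(X). \]
\end{lem}
\begin{proof}
The Noether formula \cite{Faltings, MB} states that $12h_{\Fal}=e+\Delta+\delta_{\Fal}-4g\log(2\pi)$. Equivalently,
\begin{equation}\label{noether}
12h^+(X)=e(X)+\Delta(X)+\bigl(\delta_{\Fal}(X)+2g\log(2\pi^4)\bigr).
\end{equation}
All three summands are non-negative: the first by \cite[Theorem 5]{Faltings}, the second by definition, and the third by \cite[Corollary 1.2]{Wilms1}.
\end{proof}

\subsection{Bounding the Faltings height in the heights of points}

Let $\ell$ be a non-zero linear form on $V$. For a finite place $v$, put $\|\ell\|_v=\max_{\omega\in M}|\ell(\omega)|_v$. For an infinite place $v$, let $\|\ell\|_v$ be the operator norm with respect to the hermitian norm above. These norms do not change when $(K,v)$ is replaced by a finite extension.

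\begin{defn}
Let $P\in X(\Qbar)$, and enlarge $K$ so that $P$ is rational. Let $z$ be a local parameter at $P$, and put $\ell_P(\omega)=(\omega/dz)(P)$. This form is non-zero, because the canonical system has no base points. We define
\[ h_\Omega(P)=\sum_v c_v\log\|\ell_P\|_v. \]
\end{defn}

By the product formula, any non-zero multiple of $\ell_P$ gives the same sum. In particular, $h_\Omega(P)$ does not depend on $z$.

\begin{lem}\label{hadamard}
If $\ell_{P_1},\ldots,\ell_{P_g}$ are linearly independent, then $h_{\Fal}(X)\leq\sum_{i=1}^g h_\Omega(P_i)$.
\end{lem}
\begin{proof}
The element $s=\ell_{P_1}\wedge\cdots\wedge\ell_{P_g}$ is a non-zero rational section of the dual of $\det M$. Hence $h_{\Fal}(X)=\sum_vc_v\log\|s\|_v$. At each place we have $\|s\|_v\leq\prod_i\|\ell_{P_i}\|_v$, by Hadamard's inequality or by the ultrametric inequality.
\end{proof}

\begin{prop}\label{average}
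Let $P_1,\ldots,P_d$ be distinct points of $X(\Qbar)$, where $d\geq 2g$. Then
\[ h_{\Fal}(X)\leq\frac gd\sum_{i=1}^dh_\Omega(P_i). \]
\end{prop}
\begin{proof}
Write $h_i=h_\Omega(P_i)$, and number the points so that $h_1\leq\cdots\leq h_d$. Let $1\leq k\leq g$ and $D=P_1+\cdots+P_{2k-1}$. The forms $\ell_{P_1},\ldots,\ell_{P_{2k-1}}$ span a space of dimension $g-\dim\rH^0(X,\Omega^1(-D))$. If $\rH^0(X,\Omega^1(-D))$ is non-zero, Clifford's theorem bounds its dimension by
\[ 1+\tfrac12\bigl(2g-2-(2k-1)\bigr)=g-k+\tfrac12. \]
So in all cases the span has dimension at least $k$. We can therefore choose indices $i_k\leq 2k-1$, one after the other, such that $\ell_{P_{i_1}},\ldots,\ell_{P_{i_g}}$ are independent. By Lemma \ref{hadamard} and the ordering of the $h_i$,
\[ h_{\Fal}(X)\leq\sum_{k=1}^gh_{2k-1}\leq\frac12\sum_{i=1}^{2g}h_i\leq\frac gd\sum_{i=1}^dh_i.\qedhere \]
\end{proof}

\section{Bounds for differentials on complex covers}\label{infinite}

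Let $Y$ be a compact connected Riemann surface, let $t:Y\to\p^1(\C)$ be a non-constant holomorphic map, and let $\omega$ be a holomorphic differential on $Y$. We regard $t$ as a meromorphic function, and we write $\D$ for the open unit disc.

\subsection{Discs without branch points}

\begin{lem}\label{disc}
Let $\phi:\D\to\p^1(\C)$ be an injective holomorphic map whose image contains no branch point of $t$, and suppose that $\phi(0)\neq\infty$. Then every point $P$ over $\phi(0)$ satisfies
\[ \Bigl|\frac{\omega}{dt}(P)\Bigr|\leq\frac{\|\omega\|}{\sqrt\pi\,|\phi'(0)|}. \]
\end{lem}
\begin{proof}
Lift $\phi$ to a holomorphic map $s:\D\to Y$ with $s(0)=P$, and write $s^*\omega=f(z)\,dz$. Then $f(0)=(\omega/dt)(P)\,\phi'(0)$. The mean value inequality and the injectivity of $s$ give
\[ \pi|f(0)|^2\leq\frac i2\int_{\D}|f|^2\,dz\wedge d\overline z\leq\|\omega\|^2.\qedhere \]
\end{proof}

\subsection{The fibre of a Belyi map over a sixth root of unity}

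\begin{prop}\label{sixth}
Suppose that the branch points of $t$ lie in $\{0,1,\infty\}$. Let $\zeta\in\C$ be a primitive sixth root of unity, and let $t(P)=\zeta$. Then
\[ \Bigl|\frac{\omega}{dt}(P)\Bigr|\leq\frac{\|\omega\|}{\sqrt2\,\pi}. \]
\end{prop}
\begin{proof}
The Koebe function $w/(1+w)^2$ is injective on $\D$ and omits the value $1/4$. It follows that $k(z)=4^{1/3}z(1+z^3)^{-2/3}$ is injective on $\D$ and omits the cube roots of unity $1,\zeta^2,\overline\zeta{}^2$. The M\"obius transformation $T(w)=(\zeta-\overline\zeta w)/(1-w)$ sends these three points to $\infty,0,1$, and it sends $0$ to $\zeta$. So Lemma \ref{disc} applies to $\phi=T\circ k$. We conclude by noting that $|\phi'(0)|=4^{1/3}\sqrt3>\sqrt{2\pi}$.
\end{proof}

\section{Fibres of bounded height}\label{finite}

Let $X$ be a curve over $\Qbar$ of genus $g\geq1$. Let $t:X\to\p^1_{\Qbar}$ be a finite morphism of degree $d$ whose branch points lie in the finite set $B$. Let $G$ be its monodromy group, that is, the group of the Galois closure of $\Qbar(X)/\Qbar(t)$. For a prime number $p$, we put
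\[ \rho_p(t)=\frac{\log p}{d}\sum_{k\geq1,\ p^k\mid\#G}p^k\Bigl\lfloor\frac d{p^k}\Bigr\rfloor,\qquad\text{and}\qquad \rho(t)=\sum_p\rho_p(t). \]
We keep the notation of Section \ref{invariants}. We take $K$ so large that $t$ and the points of $B$ are defined over $K$, and that the Galois closure of $K(X)/K(t)$ has group $G$.

\subsection{Differentials and Lenstra's bound for the different}

Fix a finite place $v$ of $K$, with residue characteristic $p$ and uniformizer $\varpi$. Let $|\cdot|_\gamma$ be the Gauss absolute value on $K(t)$ attached to $v$; on a polynomial it is the largest absolute value of a coefficient. Its valuation ring $A$ is the local ring of $\p^1_{O_K}$ at the generic point of the fibre over $v$, and $\varpi$ is a uniformizer of $A$. Let $A'$ be the integral closure of $A$ in $K(X)$.

For an extension $w$ of $\gamma$ to $K(X)$, let $n_w$ be the degree of the extension of completions. Then $\sum_wn_w=d$. Each $n_w$ divides the order of a decomposition group, and hence divides $\#G$.

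\begin{lem}\label{different}
For all $\omega\in M$ and all $w$, we have $|\omega/dt|_w\leq|n_w\varpi|_v^{-1}$. If $A'$ is \'etale over $A$, then $|\omega/dt|_w\leq1$.
\end{lem}
\begin{proof}
Let $\mcY$ be the normalization of $\p^1_{O_K}$ in $K(X)$, and let $\mcY'\to\mcY$ be its minimal resolution of singularities. As $g\geq1$, the regular model $\mcY'$ is obtained from $\mcX$ by successively blowing up closed points; see \cite[Sections 9.2 and 9.3]{Liu}. Each blowing-up replaces the dualizing sheaf by its pull-back twisted by the exceptional divisor. Thus $\omega$ is a global section of $\omega_{\mcY'/O_K}$.

The resolution is an isomorphism over $\Spec A'$. Over $\Spec A$, the sheaf $\omega_{\p^1_{O_K}/O_K}$ is generated by $dt$. Duality for the finite flat algebra $A'/A$ therefore identifies the restriction of $\omega_{\mcY'/O_K}$ to $\Spec A'$ with $\mathfrak D_{A'/A}^{-1}\,dt$, where $\mathfrak D_{A'/A}$ is the different; see \cite[Section 6.4]{Liu} or \cite[Section 4.2]{Jav}. Hence $\omega/dt\in\mathfrak D_{A'/A}^{-1}$. This proves the second assertion.

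For the first we repeat Lenstra's argument \cite[Proposition 4.1.1]{Jav}. The different commutes with completion. If $|\omega/dt|_w\geq|n_w\varpi|_v^{-1}$, then $(n_w\varpi)^{-1}$ lies in the inverse different of the completed extension at $w$. This is impossible, because its trace $\varpi^{-1}$ is not integral.
\end{proof}

\subsection{The values of a differential along a fibre}

Put $B'=B\setminus\{\infty\}$ and $F(t)=\prod_{b\in B'}(t-b)$. Let $a\notin B$ be an algebraic integer, and let $P_1,\ldots,P_d$ be the points of $X$ over $a$. We enlarge $K$ so that they are rational. The linear form
\[ \ell_i(\omega)=F(a)\,\frac{\omega}{dt}(P_i) \]
is a non-zero multiple of $\ell_{P_i}$.

\begin{prop}\label{fibre}
For every place $v$ of $K$ over a prime number $p$,
\[ \frac1d\sum_{i=1}^d\log\|\ell_i\|_v\leq\rho_p(t)+\sum_{b\in B'}\log^+|b|_v. \]
If $A'$ is \'etale over $A$, the term $\rho_p(t)$ can be omitted.
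\end{prop}
\begin{proof}
Let $\epsilon>0$. A finite extension of $(K,v)$ changes neither side of the inequality, and it preserves \'etaleness. So we may assume that $-\log|\varpi|_v\leq\epsilon$ and that the residue field $k(v)$ has more than $d$ elements.

For each $i$, the elements $\omega\in M$ with $|\ell_i(\omega)|_v<\|\ell_i\|_v$ form the inverse image of a proper subspace of $M\otimes k(v)$. These $d$ subspaces do not cover $M\otimes k(v)$. Hence there is an $\omega\in M$ with $|\ell_i(\omega)|_v=\|\ell_i\|_v$ for all $i$.

Consider the rational function $u=F(t)\,\omega/dt$. At a point with ramification index $m$ over a point of $B'$, the differential $dt$ vanishes to order $m-1$ and $F(t)$ vanishes to order $m$. So $u$ has no poles outside $t^{-1}(\infty)$, and its norm $N(u)$ from $K(X)$ to $K(t)$ is a polynomial in $t$. The value of this polynomial at $a$ is $\prod_i\ell_i(\omega)$. Since $|a|_v\leq1$, we get
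\[ \prod_{i=1}^d\|\ell_i\|_v=|N(u)(a)|_v\leq|N(u)|_\gamma=|F|_\gamma^d\prod_w\Bigl|\frac\omega{dt}\Bigr|_w^{n_w}. \]
We have $\log|F|_\gamma=\sum_{b\in B'}\log^+|b|_v$. In the \'etale case the product over $w$ is at most $1$, by Lemma \ref{different}. In general, the same lemma bounds its logarithm by $d\epsilon+\sum_wn_w\ord_p(n_w)\log p$. Now
\[ \sum_wn_w\ord_p(n_w)=\sum_{k\geq1}\ \sum_{w:\ p^k\mid n_w}n_w. \]
The inner sum is empty unless $p^k$ divides $\#G$. It is a multiple of $p^k$ not exceeding $d$, so it is at most $p^k\lfloor d/p^k\rfloor$. The logarithm of the product over $w$ is therefore at most $d\epsilon+d\rho_p(t)$. As $\epsilon$ was arbitrary, the proposition follows.
\end{proof}

Summing over all places gives
\begin{equation}\label{global}
\frac1d\sum_{i=1}^dh_\Omega(P_i)\leq\rho(t)+\sum_{v\nmid\infty}c_v\sum_{b\in B'}\log^+|b|_v+\sum_{v\mid\infty}c_v\max_i\log\|\ell_i\|_v.
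\end{equation}

\subsection{A sum over prime powers}

\begin{lem}\label{primes}
We have $\rho(t)\leq\min(d,\log\#G)$, and $\rho_p(t)\leq\log d$ for every prime $p$.
\end{lem}
\begin{proof}
A prime power $p^k$ contributes at most $\log p$ to $\rho_p(t)$, and it contributes only if $p^k\leq d$ and $p^k\mid\#G$. This gives $\rho_p(t)\leq\log d$ and $\rho(t)\leq\log\#G$. It also gives $\rho(t)\leq\psi(d)$, which is at most $d$ when $d\leq3$. It remains to show, for $d\geq4$, that
\[ R(d):=\sum_{m\leq d}\Lambda(m)\,m\Bigl\lfloor\frac dm\Bigr\rfloor\leq d^2. \]
Let $m\leq d$ and $k=\lfloor d/m\rfloor$. As $k\geq1$ and $(k+1)m>d$, we have
\[ km=\frac{k}{k+1}\bigl((k+1)m-d\bigr)+\frac{kd}{k+1}\leq\frac12\sum_{j=1}^k(2jm-d)+d\sum_{j=1}^k\frac1{j(j+1)}. \]
Multiply by $\Lambda(m)$ and sum over $m$. Since $\sum_{m\mid n}\Lambda(m)=\log n$, we obtain
\[ R(d)\leq\frac12S(d)+d\sum_{j\geq1}\frac{\psi(d/j)}{j(j+1)},\qquad\text{where } S(d)=\sum_{n=1}^d(2n-d)\log n. \]
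Stirling's inequality $n!\geq\sqrt{2\pi n}\,n^n\exp(-n)$ and the inequality $\log x\leq x\exp(-1)$ give
\[ S(n)-S(n-1)=(n+1)\log n-\log n!\leq n+\frac12\log\frac n{2\pi}\leq1.03n. \]
Hence $S(d)\leq0.515\,d(d+1)$. Moreover, $\sum_{j\geq1}j^{-2}(j+1)^{-1}=\pi^2/6-1<0.645$. Therefore
\[ R(d)\leq0.2575\,d(d+1)+1.04\cdot0.645\,d^2\leq0.93d^2+0.26d, \]
and this is at most $d^2$ for $d\geq4$.
\end{proof}

\subsection{The height of a Belyi curve}\label{proofmain}

\begin{thm}\label{refined}
Let $X$ be a curve over $\Qbar$ of genus $g\geq1$, and let $t$ be a Belyi map on $X$ of degree $d$ with monodromy group $G$. Then
\[ h^+(X)\leq g\,\rho(t)\leq g\min(d,\log\#G). \]
\end{thm}
\begin{proof}
Take $B=\{0,1,\infty\}$, and let $a$ be a primitive sixth root of unity. Then $F(a)=a^2-a=-1$. Proposition \ref{sixth} gives $\|\ell_i\|_v\leq(\sqrt2\,\pi)^{-1}$ at every infinite place $v$. So (\ref{global}) becomes
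\[ \frac1d\sum_{i=1}^dh_\Omega(P_i)\leq\rho(t)-\log(\sqrt2\,\pi). \]
By the Riemann--Hurwitz formula, $2g-2=d-\#t^{-1}(B)\leq d-3$. Thus Proposition \ref{average} applies, and it gives the first inequality. The second is Lemma \ref{primes}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Apply Theorem \ref{refined} to a Belyi map of least degree, and use Lemma \ref{reduction}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{modular}]
By Theorem \ref{refined} and Lemma \ref{reduction}, it suffices to find a Belyi map with $\#G\leq(128(g+1))^3$. For a Galois Belyi curve, Hurwitz's bound gives $\#G\leq84(g-1)$.

Let $X$ be the modular curve of a congruence subgroup $\Gamma$. We may assume that $-1\in\Gamma$. If $N$ is the level of $\Gamma$, then $j/1728$ is a Belyi map whose monodromy group is a quotient of $\mathrm{SL}_2(\Z/N\Z)$. So $\#G\leq N^3$. By Larcher \cite{Larcher}, the group $\Gamma$ has a cusp of width $N$, and hence $N\leq[\mathrm{SL}_2(\Z):\Gamma]$. By Zograf \cite{Zograf}, this index is at most $128(g+1)$.
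\end{proof}

\section{Belyi curves of large height}\label{large}

In this section we prove Theorem \ref{lowerthm}. The Belyi maps of genus zero from which we start are well known: they have a single ramification point over each branch point. Maps of this type and their reduction modulo primes are studied in \cite{ABEGKM, Osserman}. We use them to force many nodes on a double cover.

\subsection{Pad\'e approximants and hyperelliptic curves}

Fix an integer $g\geq2$. For $\alpha\in\Z$, put
\[ Q_\alpha(x)=\sum_{j=0}^g\binom{g-\alpha}{j}\binom{g+\alpha}{g-j}x^j\in\Z[x]. \]
The coefficients $q_j$ of $Q_\alpha$ are polynomials in $\alpha$ over $\Z[1/g!]$. We have $Q_\alpha(0)=\binom{g+\alpha}g$, and Vandermonde's identity gives $Q_\alpha(1)=\binom{2g}g$. The relation
\[ (j+1)(j+1+\alpha)q_{j+1}=(j-g)(j-g+\alpha)q_j \]
shows that $Q_\alpha$ is killed by the operator $D_\alpha=\theta(\theta+\alpha)-x(\theta-g)(\theta-g+\alpha)$, where $\theta=x\,d/dx$. In other words, $Q_\alpha$ solves the hypergeometric equation
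\begin{equation}\label{ode}
x(1-x)y''+\bigl(1+\alpha+(2g-\alpha-1)x\bigr)y'-g(g-\alpha)y=0.
\end{equation}

\begin{lem}\label{pade}
Let $a>g$ be an integer. Then $(x-1)Q_aQ_{-a}$ is separable of degree $2g+1$, and $f=x^aQ_a/Q_{-a}$ is a Belyi map of degree $a+g$ which fixes $0$, $1$ and $\infty$.
\end{lem}
\begin{proof}
As $a>g$, both $\binom{g+a}g$ and $\binom{g-a}g$ are non-zero. So $Q_a$ and $Q_{-a}$ have degree $g$, and they vanish neither at $0$ nor at $1$. The identity $D_{-a}\circ x^a=x^a\circ D_a$ shows that $x^aQ_a$ and $Q_{-a}$ both solve (\ref{ode}) with $\alpha=-a$. Their Wronskian is therefore
\[ (x^aQ_a)'Q_{-a}-x^aQ_aQ_{-a}'=Cx^{a-1}(1-x)^{2g}, \]
and the lowest coefficient gives $C=aQ_a(0)Q_{-a}(0)\neq0$. A multiple root of $Q_aQ_{-a}$ would be a zero of the Wronskian other than $0$ and $1$. This proves the first assertion, and shows that $\deg f=a+g$.

The finite poles of $f$ are simple, and $f'=Cx^{a-1}(1-x)^{2g}/Q_{-a}^2$. So $f$ ramifies only at $0$, $1$ and $\infty$. It fixes $0$ and $\infty$, and it fixes $1$ because $Q_a(1)=Q_{-a}(1)$.
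\end{proof}

\begin{defn}
For an integer $a>g$, let $X_{g,a}$ be the hyperelliptic curve of genus $g$ given by
\[ y^2=(x-1)\,Q_a(x)\,Q_{-a}(x). \]
\end{defn}

The map $f$ sends every branch point of $x:X_{g,a}\to\p^1$ into $\{0,1,\infty\}$. Hence $f\circ x$ is a Belyi map, and
\begin{equation}\label{degree}
\deg_B(X_{g,a})\leq2(a+g).
\end{equation}

\begin{lem}\label{common}
Let $p>2g$ be a prime, and suppose that $a\equiv k\pmod p$ with $|k|<g$. Then there are $g-|k|$ distinct elements of $\overline\F_p\setminus\{0,1\}$ which are simple roots of both $Q_a$ and $Q_{-a}$ modulo $p$.
\end{lem}
\begin{proof}
Put $\kappa=|k|$. Modulo $p$, the polynomials $Q_a$ and $Q_{-a}$ agree with $Q_\kappa$ and $Q_{-\kappa}$ in some order. Comparing coefficients gives $Q_{-\kappa}=x^\kappa Q_\kappa$. The polynomial $Q_\kappa$ has degree $g-\kappa$. Its leading coefficient and its constant term equal $\binom{g+\kappa}g$, and its value at $1$ is $\binom{2g}g$. These integers are prime to $p$. So the reduction of $Q_\kappa$ has $g-\kappa$ roots, counted with multiplicity, and none of them is $0$ or $1$.

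Suppose that one of these roots has multiplicity $m\geq2$. As $m\leq g<p$, the first term of (\ref{ode}) vanishes there to order exactly $m-2$. The other terms vanish to order at least $m-1$. This is a contradiction.
\end{proof}

\subsection{Loops in reduction graphs}

Let $X$, $K$ and $\mcX$ be as in Section \ref{invariants}, with $g\geq2$. Let $v$ be a finite place, with residue characteristic $p_v$ and ramification index $e_v$ over $\Q$. The \emph{reduction graph} $\Gamma_v$ is the dual graph of the geometric fibre of $\mcX$ at $v$, with all edges of length $1/e_v$. Thus
\begin{equation}\label{length}
\Delta(X)=\sum_{v\nmid\infty}c_v\length(\Gamma_v)\log p_v.
\end{equation}
For a vertex $z$, let $q(z)$ be the geometric genus of the corresponding component, and put $K(z)=2q(z)-2+\mathrm{valence}(z)$. The integers $K(z)$ add up to $2g-2$, and they are non-negative because $\mcX$ is minimal.

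We recall a result of Zhang. Regard $\Gamma_v$ as an electrical network, and let $r(\cdot,\cdot)$ be the effective resistance. The admissible measure $\mu$ on $\Gamma_v$ gives mass $q(z)/g$ to a vertex $z$. On an edge of length $l$ it has density $1/(g(l+l'))$, where $l'\in[0,\infty]$ is the resistance between the ends of the edge once the edge is removed. Put
\[ \varepsilon(\Gamma_v)=\sum_zK(z)\int_{\Gamma_v}r(z,y)\,d\mu(y). \]
Zhang \cite[Sections 3--5]{Zhang} proves that
\begin{equation}\label{zhang}
e(X)\geq\sum_{v\nmid\infty}c_v\,\varepsilon(\Gamma_v)\log p_v.
\end{equation}
The difference of the two sides is the normalized self-intersection of his admissible dualizing sheaf.

By a \emph{loop} we mean a circle in $\Gamma_v$ with a base point, all of whose other points have valence two in $\Gamma_v$ and carry no genus.

\begin{lem}\label{loops}
Suppose that $\Gamma_v$ contains loops of total length $\lambda$ which are disjoint away from their base points. Then $\varepsilon(\Gamma_v)\geq\lambda/6$.
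\end{lem}
\begin{proof}
On a loop of length $l$, the measure $\mu$ has density $1/(gl)$. Let $y$ be the point of the loop at arc length $s$ from the base point $z_0$. If $K(z)\neq0$, then every path from $z$ to $y$ passes through $z_0$. Hence $r(z,y)\geq r(z_0,y)=s(l-s)/l$. The contribution of the loop to $\varepsilon(\Gamma_v)$ is thus at least
\[ (2g-2)\int_0^l\frac{s(l-s)}l\,\frac{ds}{gl}=\frac{g-1}{3g}\,l\geq\frac l6. \]
The contribution of the rest of the graph is non-negative.
\end{proof}

In the terminology of \cite{DDMM}, the pairs of roots given by Lemma \ref{common} are twins. The next lemma is the standard description of their effect on the reduction; we include a proof.

\begin{lem}\label{twins}
Let $X=X_{g,a}$, let $p$ and $k$ be as in Lemma \ref{common}, and let $v$ lie over $p$. Then $\Gamma_v$ contains $g-|k|$ loops, each of length at least $2$, which meet only in their common base point.
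\end{lem}
\begin{proof}
Embed $K$ in $\C_p$ by means of $v$, and let $X^{\an}$ be the Berkovich curve over $\C_p$, metrized so that $p$ has valuation $1$. The graph $\Gamma_v$ embeds isometrically in $X^{\an}$. Its complement is a disjoint union of open discs, each attached to $\Gamma_v$ at a single point; see \cite{BPR}. In particular, every circle in $X^{\an}$ lies in $\Gamma_v$.

Put $H=(x-1)Q_aQ_{-a}$. The reduction of $H$ has a simple zero at $1$, so it is not a square. Therefore exactly one point $z_0$ of $X^{\an}$ lies over the Gauss point of the $x$-line.

Take one of the common roots of Lemma \ref{common}. By Hensel's lemma it lifts to a root $\xi$ of $Q_a$ and a root $\eta$ of $Q_{-a}$, both in an unramified extension of $\Q_p$. They are distinct by Lemma \ref{pade}, so $s=\ord_p(\xi-\eta)$ is a positive integer. On the open disc $|x-\xi|<1$ we have $H=(x-\xi)(x-\eta)H_1$, where $H_1$ is an integral polynomial with $|H_1(\xi)|=1$. As $p$ is odd, $H_1$ has an analytic square root on this disc. The functions
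\[ u_\pm=x-\frac{\xi+\eta}2\pm\frac y{\sqrt{H_1}} \]
satisfy $u_+u_-=(\xi-\eta)^2/4$. They identify the inverse image of the disc in $X^{\an}$ with the open annulus $|p|^{2s}<|u_+|<1$.

The skeleton of this annulus is an open interval of length $2s\geq2$. Both of its ends converge to points over the Gauss point, that is, to $z_0$. So its closure is a circle, which must lie in $\Gamma_v$. The points of the annulus carry no genus. A branch of $\Gamma_v$ leaving the circle inside the annulus would be a finite tree in an open disc. It would end in a vertex with $K(z)=-1$, which is excluded. Thus the circle is a loop based at $z_0$. Distinct common roots give disjoint annuli, and the lemma follows.
\end{proof}

We now put
\[ L(g,a)=\sum_{|k|<g}(g-|k|)\sum_{\substack{p\mid a-k\\ p>2g}}\log p. \]

\begin{prop}\label{lowerL}
For all integers $a>g\geq2$,
\[ \Delta(X_{g,a})\geq2L(g,a),\qquad e(X_{g,a})\geq\tfrac13L(g,a),\qquad h^+(X_{g,a})\geq\tfrac16L(g,a). \]
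\end{prop}
\begin{proof}
A prime $p>2g$ divides $a-k$ for at most one $k$ with $|k|<g$. If it does, then by Lemma \ref{twins} the graph $\Gamma_v$ contains loops of total length at least $2(g-|k|)$ for every $v$ over $p$. The first inequality now follows from (\ref{length}), and the second from (\ref{zhang}) and Lemma \ref{loops}. The third follows from the first and Lemma \ref{reduction}.
\end{proof}

\subsection{The choice of the exponent}

\begin{proof}[Proof of Theorem \ref{lowerthm}]
By (\ref{degree}) and Proposition \ref{lowerL}, it suffices to find an integer $a>g$ with $2(a+g)\leq d$ for which $L(g,a)$ is at least an absolute positive constant times $g^2\log(d/g)$.

Suppose first that $\log(d/g)\leq16$. We take $a=3g$, which is allowed because $d\geq8g$. Then
\[ L(g,3g)=\sum_{2g<p<4g}(g-|p-3g|)\log p. \]
This sum is positive for every $g$ by Bertrand's postulate, and it is asymptotic to $g^2$ by the prime number theorem. So it is at least $c_0g^2$ for an absolute constant $c_0>0$, which settles this case.

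Suppose now that $\log(d/g)>16$. Put $n=\lfloor d/5\rfloor$, so that $n\geq d/6>2g$. Every integer $a$ with $n<a\leq2n$ satisfies $a>g$ and $2(a+g)\leq d$. For given $k$ and $p$, at least $n/p-1$ of these integers are congruent to $k$ modulo $p$. Since $\sum_{|k|<g}(g-|k|)=g^2$, we get
\[ \frac1n\sum_{n<a\leq2n}L(g,a)\geq g^2\sum_{2g<p\leq n}\Bigl(\frac1p-\frac1n\Bigr)\log p. \]
By Mertens' theorem, $\sum_{p\leq x}(\log p)/p$ differs from $\log x$ by at most $2$ for all $x\geq1$. The right-hand side is therefore at least
\[ g^2\Bigl(\log\frac n{2g}-4-\frac{\psi(n)}n\Bigr)\geq g^2\Bigl(\log\frac dg-8\Bigr)\geq\frac12g^2\log\frac dg. \]
At least one value of $L(g,a)$ is as large as the average, and this completes the proof.
\end{proof}

\section{Heights of covers with arbitrary branch locus}

We return to the notation of Section \ref{finite}. The estimates proved there allow any finite set $B$, so that no appeal to Belyi's theorem is needed.

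\subsection{Covers of the projective line}

By Lemmas \ref{primes} and \ref{reduction}, the following result implies Theorem \ref{coverthm}.

\begin{thm}\label{coverthm2}
Let $X$ be a curve over $\Qbar$ of genus $g\geq1$, and let $t:X\to\p^1_{\Qbar}$ be a finite morphism whose branch points lie in the finite set $B$. Then
\[ h^+(X)\leq g\Bigl(\rho(t)+\sum_{b\in B}(1+h(b))\Bigr). \]
\end{thm}
\begin{proof}
Put $N=\#B'$; this is positive because $g\geq1$. Let $a$ be a root of unity not in $B$, and let $v$ be an infinite place. We apply Lemma \ref{disc} to the disc with centre $a$ and radius $\min_{b\in B'}|a-b|_v$. The radius cancels one factor of $|F(a)|_v$, and each other factor satisfies $|a-b|_v\leq2\max(1,|b|_v)$. Hence
\[ \log\|\ell_i\|_v\leq(N-1)\log2-\tfrac12\log\pi+\sum_{b\in B'}\log^+|b|_v. \]
We have $(N-1)\log2+\frac12\log(2\pi)\leq N$. So (\ref{global}) shows that some point $P$ over $a$ satisfies
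\[ h_\Omega(P)+\log(\sqrt2\,\pi)\leq\rho(t)+N+\sum_{b\in B'}h(b). \]
Letting $a$ vary, we obtain infinitely many such points. No non-zero regular differential vanishes at all of them. Therefore $g$ of them give linearly independent forms $\ell_P$, and Lemma \ref{hadamard} finishes the proof.
\end{proof}

To bound the invariants of a cover of an arbitrary curve, one composes it with a fixed map from that curve to $\p^1_{\Qbar}$ and applies Theorem \ref{coverthm2}.

\subsection{Covers of open subschemes of $\p^1_{\Z}$}

In the situation of the next corollary, Edixhoven, de Jong and Schepers \cite[Conjecture 5.1]{EdJoSc} predicted a bound which is polynomial in $d$ and $l$. Javanpeykar \cite[Section 6]{Jav} proved a bound $d^a$, with an exponent $a$ depending on $U$. Following him, we define the height of a cover as the sum of the stable Faltings heights of the geometric components of its compactified generic fibre. Components of genus zero contribute $0$.

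\begin{cor}
For every non-empty open subscheme $U$ of $\p^1_{\Z}$ there is a constant $C_U$ with the following property. For every prime number $l$, every finite \'etale cover of $U_{\Z[1/l]}$ of degree $d\geq2$ has height at most $C_U\,d\log d$.
\end{cor}
\begin{proof}
Let $B$ be the complement of $U(\Qbar)$ in $\p^1(\Qbar)$. Let $S$ consist of $l$ and of the finitely many primes over which the fibre of $U$ is empty. Then $\#S$ is bounded in terms of $U$.

Consider a geometric component $X$ of degree $d_X$ and genus $g_X\geq1$. At a place over a prime outside $S$, the algebra $A'/A$ is \'etale, so the term $\rho_p(t)$ can be omitted from Proposition \ref{fibre}. Thus (\ref{global}) and Theorem \ref{coverthm2} hold with $\sum_{p\in S}\rho_p(t)$ in place of $\rho(t)$. By Lemma \ref{primes},
\[ h_{\Fal}(X)\leq g_X\Bigl(\#S\cdot\log d+\sum_{b\in B}(1+h(b))\Bigr). \]
The Riemann--Hurwitz formula gives $g_X\leq d_X\#B/2$, and the degrees of the components add up to $d$. Summing over the components proves the corollary.
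\end{proof}

\end{document}
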